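\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\dl}{\langle\langle}
\newcommand{\dr}{\rangle\rangle}
\newcommand{\C}[1]{{\mathcal #1}}
\newcommand{\KK}{\mathbf K}
\newcommand{\GG}{\mathbf G}
\newcommand{\GA}{\boldsymbol\Gamma}
\newcommand{\TT}{\mathsf T}
\newcommand{\NN}{\mathsf N}
\newcommand{\ad}{{\rm ad}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Boundedness of S-arithmetic groups of types $D_4$ and $E_6$}
\author{Claude}
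\date{Autonomous unpublished manuscript}

\begin{abstract}
A group has finite conjugacy width if each conjugacy class generates its normal closure in a bounded number of steps. This is known for split S-arithmetic groups of higher rank and, under the Generalized Riemann Hypothesis, for certain anisotropic spin groups. We prove it unconditionally for S-arithmetic groups of types $D_4$ and $E_6$ that are quasi-split at a place of $S$ and have no real form $E_{6(-26)}$. Triality forms and anisotropic forms are included. In particular, every lattice in a complex or quasi-split simple Lie group of these types is bounded and has finite commutator width. We also show that the cocompact ones are never strongly bounded.
\end{abstract}

\maketitle

\section{Introduction}

Lattices of higher rank are expected to be generated very quickly by their conjugacy classes. For split groups this is well understood. K\k{e}dra, Libman and Martin \cite{KLM} introduced \textit{strong boundedness} and established it for $\SL_n(\mathbb Z)$, $n\geq3$. Trost proved it for S-arithmetic Chevalley groups of rank at least $2$ \cite{Tr1} and for $\SL_2$ over rings of S-integers with infinitely many units \cite{Tr2}. These proofs rest on bounded generation by root elements. Cocompact arithmetic lattices are not boundedly generated at all \cite{CRRZ}, and the closest earlier result for them is due to Avni and Meiri:

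\begin{theorem}\cite{AM}
Assume the Generalized Riemann Hypothesis. Let $f$ be an anisotropic quadratic form in at least $17$ variables over a number field and let $S$ contain a non-archimedean place. Then the S-arithmetic subgroups of ${\rm Spin}_f$ have finite conjugacy width.
\end{theorem}

They also treat some archimedean sets $S$, and they conjecture a quantitative version for all groups of higher rank. Their setting is the geometry of a quadratic space. A triality form of $D_4$, or a form of $E_6$ with a non-trivial Tits algebra, has no comparably small representation over its field of definition. The anisotropic groups of these two types are also the ones outside type $A$ which the classical work on the congruence subgroup problem left open \cite{PrR}. They are covered by our main result:

\begin{theorem}\label{main}
Let $G$ be a simply connected, absolutely almost simple group of type $D_4$ or $E_6$ over a number field $K$. Let $S$ be a finite set of places containing the archimedean ones. Assume that $G$ is quasi-split at some $v_0\in S$ and is not of type $E_{6(-26)}$ at any real place. Let $\Gamma\subset G(K)$ be S-arithmetic and let $\gamma\in\Gamma$ be non-central. Then there is a $k\in\mathbb N$ such that each element of the finite index subgroup $\dl\gamma\dr$ is a product of at most $k$ conjugates of $\gamma^{\pm1}$.
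\end{theorem}

As in \cite{Mor,AM}, we pass to an ultrapower, where the claim becomes a congruence subgroup problem. The main idea is to work inside the long root subgroups $\SU_3$ of $G$, while applying strong approximation to the centralizers \emph{in $G$} of their subgroups $\SU_2$. The resulting information is carried from one $\SU_3$ to the next along galleries in a generalized hexagon.

We also need a bounded version of the Margulis--Platonov description of normal subgroups of $G(K)$, which we prove using Kai's theorem on linear patterns of primes \cite{Kai}. The qualitative description has recently been announced for all types \cite{OAI}, but we do not use it.

For Lie groups we obtain a statement about all lattices, together with a limit to how far the split case can be imitated:

\begin{theorem}\label{lie}
Let $\Gamma$ be a lattice in a connected Lie group with finite center that is locally isomorphic to one of
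\[
{\rm SO}(4,4),\quad{\rm SO}(5,3),\quad{\rm SO}_8(\mathbb C),\quad E_{6(6)},\quad E_{6(2)},\quad E_6(\mathbb C).
\]
\begin{enumerate}
\item The group $\Gamma$ is bounded and has finite conjugacy width. Every word has finite width in $\Gamma$.
\item If $\Gamma$ is cocompact, then $\Delta_k(\Gamma)=+\infty$ for all large $k$.
\end{enumerate}
\end{theorem}

For these Lie groups, part (1) answers the question of Burger and Monod on commutator width (see \cite{AM}).

Section 2 fixes notation. Section 3 reduces Theorem~\ref{main} to three technical theorems, which are proven in Sections 4, 5 and 6. Section 7 contains the proof of Theorem~\ref{lie}.

\section{Basic definitions and notions}

\begin{definition}
Let $\Gamma$ be a group and $X\subset\Gamma$. We write $[x,y]=xyx^{-1}y^{-1}$.
\begin{enumerate}
\item For $g$ in the normal closure $\dl X\dr$, let $\|g\|_X$ be the least number of conjugates of elements of $X^{\pm1}$ with product $g$.
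\item $\Gamma$ has \textit{finite conjugacy width} if $\|\cdot\|_\gamma$ is bounded on $\dl\gamma\dr$ for each $\gamma$. It is \textit{bounded} if all its conjugation invariant norms are bounded.
\item $\Delta_k(\Gamma)$ is the supremum of the diameters of $\|\cdot\|_X$ over all $X$ with $|X|\leq k$ and $\dl X\dr=\Gamma$. If $\Delta_k(\Gamma)<+\infty$ for all $k$, then $\Gamma$ is \textit{strongly bounded}.
\end{enumerate}
\end{definition}

We freely use strong and weak approximation \cite{PR} and the normal subgroup theorem \cite{Mar}. We also use the Hasse principle, with weak approximation, for flag varieties, for smooth points of geometrically irreducible quadrics, and for torsors under simply connected groups or under tori of dimension at most $2$. Torsors under simply connected groups have points at all finite places.

If irreducible subvarieties through $1$ generate a group $H$, then a product of at most $2\dim H$ of them and their inverses is dominant. Over a local field, a bounded product of neighborhoods of $1$ in smooth such subvarieties is therefore a neighborhood of $1$ in $H$. We call this the \textit{generation principle}.

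\begin{lemma}\label{local}
Let $H$ be simply connected, absolutely almost simple and not of type $E_8$. The following hold with $c$ depending only on $\dim H$.
\begin{enumerate}
\item Let $H$ be defined over a $p$-adic field $F$, let $\lambda\neq1$ be an $F$-cocharacter and let $U$ be a neighborhood of $1$. Then $H(F)=(\bigcup_t\lambda(t)U\lambda(t)^{-1})^c$.
\item Let $H$ be defined over $K$, let $x\in H(K)$ be non-central and let $U\subset H(\mathbb A_S)$ be an open subgroup. Then the products of $c$ elements $[u,x]^{\pm1}$, $u\in U$, contain an open subgroup.
\end{enumerate}
\end{lemma}

Here $\mathbb A_S$ is the ring of adeles outside $S$.

\begin{proof}
(1) The union contains the unipotent radicals of the two parabolic subgroups defined by $\lambda$. A bounded product of these is a neighborhood of $1$ normalized by a maximal split torus. It therefore contains the unipotent radicals of two opposite minimal parabolic subgroups. These generate $H(F)$ for every field $F$ of characteristic $0$ and cohomological dimension at most $2$ over whose finite extensions index equals exponent \cite[\S4]{CGP}. Ultraproducts of $p$-adic fields are such fields, so the number of factors is bounded.

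(2) The generation principle deals with each single place. Consider a dominant map $(u_i)\mapsto\prod[u_i,x]^{\pm1}$. For almost all residue fields, the image of its smooth points has density bounded below, by the Lang--Weil estimates. The cube of this image is then the whole finite group \cite{NP}, and Hensel's lemma finishes the proof.
\end{proof}

Next, let $\theta$ be the highest root of $G$ and $\alpha$ the simple root not orthogonal to $\theta$. Grade each root by its coefficient at $\alpha$ and by the sum of its coefficients at the neighbors of $\alpha$. The non-zero degrees form a root system $G_2$ with basis $\alpha,\beta$, and each long degree belongs to a single root.

\begin{definition}
Let $L/K$ be a quadratic \'etale algebra. A \textit{chamber} over $L$ is a parabolic $L$-subgroup $C$ of the type given by the non-negative degrees, such that $C$ is opposite to its Galois conjugate $\bar C$. Two chambers are \textit{adjacent} if they lie in a common parabolic subgroup of the type obtained by adding $-\alpha$ or $-\beta$. A \textit{gallery} is a sequence of successively adjacent chambers.

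With respect to the Levi subgroup $C\cap\bar C$, let $A(C)$ be generated by the six long root groups and $B(C)$ by those of $\pm\theta$. A \textit{long subgroup} is a subgroup geometrically conjugate to $B(C)$. Its centralizer is denoted by $Z(\cdot)$.
\end{definition}

Both $A(C)$ and $B(C)$ are defined over $K$, and $A(C)$ is the special unitary group of a hermitian space $(L^3,h)$. For an anisotropic vector $e$, let $B_e$ be its stabilizer in $A(C)$. Let $\TT_e\cong L^1$ be the torus acting by scalars on $Le$ and on $e^\perp$. The $B_e$ are the long subgroups of $A(C)$. The group $Z(B)$ is simply connected of type $A_1^3$ or $A_5$. If $B$ is split, then $Z(B)$ is the derived group of a Levi subgroup.

Adjacent chambers have the same $A$ or the same $B$. In either case $B(C')\subset A(C)$ for $C'$ adjacent to $C$.

\begin{lemma}\label{gallery}
Let $P\neq\emptyset$ be a finite set of places and $K_P=\prod_{v\in P}K_v$.
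\begin{enumerate}
\item If $G$ is quasi-split at $P$, then it has a chamber over a quadratic field split at $P$.
\item There is an absolute constant $k$ with the following property. Let $C$ be a chamber over $L$ and $U$ a neighborhood of $1$ in $G(K_P)$. Then every chamber over $L$ close enough to $C$ at $P$ is joined to $C$ by a gallery of length $k$ inside $UC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over a $p$-adic field, a group of type $E_6$ has a parabolic subgroup of the required type. A group of type $D_4$ becomes quasi-split over any quadratic extension not contained in the splitting field of its diagram \cite{Tits}. Choose $L$ accordingly, complex at the real places outside $P$, and apply the Hasse principle. Being opposite to the conjugate is a generic condition.

(2) By a dimension count, $UC$ is a neighborhood of $C$. The unipotent radical $R$ of $\bar C$ is generated by the vector groups $R_{-\alpha}$ and $R_{-\beta}$. By induction on the nilpotency class, an alternating product map with a bounded number $k$ of such factors has a polynomial section. Conjugate the section by an $L$-point of the center of $C\cap\bar C$ that contracts $R$ at $P$. It follows that each $x\in R(L)$ close to $1$ at $P$ is a product $x_1\cdots x_k$ with all $x_i$ close to $1$. The chambers $x_1\cdots x_jC$ form the gallery.
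\end{proof}

Finally, we fix a non-principal ultrapower over $\mathbb N$ and write $\KK={}^*K$. From now on, number fields, algebraic groups, finite sets of places, adeles and basic neighborhoods are internal, unless we call them standard. We mostly omit the stars. All the facts above transfer. Abstract subgroups may be external, and products of group elements always have standard length.

\section{The proof of Theorem~\ref{main}}

Let $N_0$ be the normal closure of $\gamma$ in ${}^*\Gamma$. Fix a standard congruence subgroup of $G(K)$. Intersecting it with finitely many conjugates of $N_0$, we get a normal subgroup $N\subset N_0$ of its ultrapower that contains a standard S-arithmetic subgroup.

By Lemma~\ref{local}(2), the closure of $N$ contains a standard compact open subgroup $W=\prod_{v\notin S}W_v$ of $G(\mathbb A_S)$. We replace $N$ by $N\cap W$. Then $N$ is dense in $W$ and normal in
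\[
\GA:=G(\KK)\cap W.
\]
This remains true if we shrink $W$ and intersect $N$ with it.

Fix a standard chamber $C_0$ over a quadratic field $L$ split at $v_0$. Put $A_0=A(C_0)$ and $B_0=B(C_0)$. Choose a large standard finite set $m\neq\emptyset$ disjoint from $S$, and call the places outside $S\cup m$ \textit{good}. We may assume that at good places $G$ is quasi-split, $B_0$ is split, the residue characteristic is odd, and $W_v$ is hyperspecial and perfect of bounded commutator width. Let $\GG$ be the adelic group of $G$ over the good places and put
\[
\Lambda:=\{g\in G(\KK)\mid g\in W_v\text{ for all }v\in m\}.
\]
This is a dense subgroup of $W_m\times\GG$. We take $W_m$ torsion-free, and so small that $gC_0$ is joined to $C_0$ by a gallery for all $g\in\Lambda$.

The proofs of the next three theorems are postponed. In the first two, ``close to $1$'' refers to the adelic topology.

\begin{theorem}\label{tech1}
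For each $g\in\Lambda$, the groups $N$ and $gNg^{-1}$ contain the same elements close enough to $1$.
\end{theorem}

\begin{theorem}\label{tech2}
Assume that for each $g\in\Lambda$ one has $[g,c]\in N$ for all $c\in\Lambda$ close enough to $1$. Then $N$ has finite index in $\GA\cap N[\Lambda,\Lambda]$.
\end{theorem}

\begin{theorem}\label{tech3}
A normal subgroup of $\Lambda$ with a standard element $\neq1$ contains $\Lambda\cap W'_m$ for a standard open subgroup $W'_m\subset W_m$. In particular it has finite index.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the set of $g\in\Lambda$ such that $[g,c]\in N$ for all $c$ close enough to $1$. By Theorem~\ref{tech1} it is a normal subgroup of $\Lambda$, and it contains $N$. By Theorem~\ref{tech3} we may shrink $W_m$ so that it is all of $\Lambda$. Theorem~\ref{tech3} also shows that $[\Lambda,\Lambda]$ has finite index in $\Lambda$. Theorem~\ref{tech2} now gives $[\GA:N]<\infty$.

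Hence ${}^*\Gamma=RN_0$ for a finite set $R\ni1$ of coset representatives. The group $N_0$ is the increasing union of the internal balls $\{\|g\|_\gamma\leq k\}$. By countable saturation, the $R$-translates of one ball cover ${}^*\Gamma$. That ball equals $N_0$, and the theorem follows by transfer.
\end{proof}

\section{Centralizers, galleries and the proof of Theorem~\ref{tech1}}

For $y\in\GG$ put $N_y=gNg^{-1}$, where $g\in\Lambda\cap yW$. Let $\C M$ be the set of intersections of a standard finite number of the $N_y$.

Let $H$ be $G$, or one of the groups $A(C)$, $B_e$ for a chamber over $L$. Call a subgroup of $\Lambda\cap H$ \textit{large} if it is non-trivial and normalized by all elements of $H(\KK)$ close to $1$. As $H$ is isotropic at $v_0$, a large subgroup is Zariski dense. Its closure in $H(\mathbb A_S)$ is open by Lemma~\ref{local}(2). Taking commutators shows that its intersection with an open subgroup, or with another large subgroup, is large. Lemma~\ref{local}(1) gives moreover:
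\begin{equation}\label{dense}
\begin{minipage}{0.85\textwidth}
If $H$ is quasi-split at a finite set $P$ of good places, then the closure of a non-trivial normal subgroup of $\Lambda\cap H$ contains $H(\KK_P)$.
\end{minipage}
\end{equation}

\begin{lemma}\label{meet}
A large subgroup $M$ of $A(C)$ meets every $B_e$ non-trivially.
\end{lemma}

\begin{proof}
For generic $n\in M$, the space $e^\perp\cap n^{-1}e^\perp$ is an anisotropic line $La$ with $na\notin La$. Since $v_0$ splits in $L$, the torus $\TT_a$ has an S-unit of infinite order. A power $z\neq1$ of it normalizes $M$. Then $[n,z]\in M$ is non-trivial, and it fixes $e$ because $e\perp a,na$.
\end{proof}

The group $N\cap B_0$ is large. Applying the lemma along galleries shows that $N\cap B(gC_0)$ is large for all $g\in\Lambda$. Hence $M\cap B_0$ is large for all $M\in\C M$.

Now fix $A=A(C)$, where $C$ is joined to $C_0$ by a gallery. Applying the lemma along this gallery, we see that each $M\in\C M$ meets $A$ and all $B_e\subset A$ in large subgroups. The next lemma is the key step.

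\begin{lemma}\label{key}
Let $a$ be anisotropic, $z\in\TT_a\cap\GA$ and $y\in\GG$. Then $[z,c]\in N_y$ for all $c\in N\cap A$ close enough to $1$.
\end{lemma}

\begin{proof}
The claim holds for $y=1$ and depends only on $yW$. Suppose it holds for $y$. Let $e\perp a$ be an anisotropic rational vector and let $\delta\in Z(B_e)(\KK_P)$, where $P$ is a finite set of good places outside which $y\in W$. We prove the claim for $\delta y$.

Put $M=N_y\cap N_{\delta y}$ and choose $n\in B_e\cap M\cap z^{-1}Mz$ with $na\notin La$. For $c\in N\cap A$ close to $1$, the element
\[
w:=[z,cn]=[z,c]\cdot c[z,n]c^{-1}
\]
lies in $[z,c]M$, hence in $N_y$. It fixes a vector $e'$ orthogonal to $a$ and $cna$, and we can take $e'$ close to $e$ at $P$. So $Z(B_{e'})(\KK_P)$ has an element close to $\delta$.

The group $Z(B_{e'})$ is simply connected, and it is quasi-split at $v_0$ because $B_{e'}$ splits there. Strong approximation therefore yields $\delta'\in Z(B_{e'})\cap\Lambda$ with $\delta'yW=\delta yW$. Since $\delta'$ commutes with $w$, we get $w\in\delta'N_y\delta'^{-1}=N_{\delta y}$. Thus $[z,c]\in N_{\delta y}$.

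It remains to reach each coset $yW$ in boundedly many such steps. Let $v$ be good and let $\C Z$ be the union of the $Z(B_e)(\KK_v)$ over the local anisotropic vectors $e\perp a$. For two orthogonal such vectors, the groups $Z(B_e)$ contain the root groups of two different pairs of opposite short degrees, so they generate $G$. Hence a bounded power of $\C Z$ is a neighborhood of $1$.

The plane $a^\perp$ represents $-h(a,a)$ at $v$, so one of the $B_e$ is split. Then $\C Z$ contains the image of a non-trivial cocharacter. By Lemma~\ref{local}(1), a bounded power of $\C Z$ is $G(\KK_v)$. Do this at all places where $y\notin W_v$, and approximate the vectors $e$ that occur by rational vectors in $a^\perp$.
\end{proof}

Let $Y_A$ be the set of $g\in\Lambda\cap A$ such that, for each $M\in\C M$, one has $[g,c]\in M$ for all $c\in A(\KK)$ close enough to $1$.

\begin{proposition}\label{YA}
$Y_A$ is a non-trivial normal subgroup of $\Lambda\cap A$.
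\end{proposition}

\begin{proof}
Consider the group of nets in $\Lambda\cap A$, indexed by the open subgroups of $W$, that tend to $1$. Let $\C C$ be its quotient by the nets that eventually lie in each $M\in\C M$. Then $\Lambda\cap A$ acts on $\C C$ with kernel $Y_A$.

Let $\C N\unlhd\C C$ be the image of the nets in $N$. By Lemma~\ref{key}, the elements of $\GA\cap A$ acting trivially on $\C N$ form a large subgroup. Its intersection $R$ with $N$ is large, and it acts trivially on both $\C N$ and $\C C/\C N$. The automorphisms with this property commute with each other. So $1\neq[R,R]\subset Y_A$.
\end{proof}

\begin{lemma}\label{insert}
Let $M\in\C M$ and $b',b'',d',d''\in Y_A$. Assume that $b'^{-1}d'$ and $b''^{-1}d''$ lie in the closure of $M\cap Y_A$. Then $[d',d'']$ is obtained from the word $b'b''b'^{-1}b''^{-1}$ by inserting elements of $M$.
\end{lemma}

\begin{proof}
Write $d''=b''\mu c$ with $\mu\in M\cap Y_A$, and with $c$ so close to $1$ that $cd'^{-1}c^{-1}=\nu d'^{-1}$ for some $\nu\in M\cap Y_A$. Then $[d',d'']=d'xd'^{-1}\mu^{-1}b''^{-1}$ with $x=b''\mu\nu\in Y_A$. Now write $d'=b'\mu'c'$ with $\mu'\in M$, and with $c'$ so close to $1$ that $c'xc'^{-1}\in Mx$.
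\end{proof}

\begin{proof}[Proof of Theorem~\ref{tech1}]
The $y\in\GG$ for which $N_y$ and $N$ agree near $1$ form a subgroup containing $W\cap\GG$. By Lemma~\ref{local}(1), it suffices to show that this subgroup contains all $\eta=[\eta',\eta'']$ with $\eta',\eta''\in B_0(\KK_P)$, where $P$ is a finite set of good places. Since $\eta^{-1}$ has the same form, it is enough to show that each $g\in N$ close to $1$ lies in $N_{\eta^{-1}}$.

Let $y$ run through the words of length at most $4$ in $\eta'^{\pm1},\eta''^{\pm1}$. Put $M=\bigcap N_y$ and $U=G(\KK_P)\cap\bigcap yWy^{-1}$. We say that a subgroup of $H(\KK)$ \textit{covers} $U'\subset U$ if its closure contains $H(\KK_P)\cap U'$.

Consider a gallery $C_0,\dots,C_k$ with $k$ as in Lemma~\ref{gallery}, where $C_j=\kappa_jC_0$ at $P$ with $\kappa_j\in U$. Put $A_j=A(C_j)$ and $B_j=B(C_j)$, so that $B_j,B_{j+1}\subset A_j$. We claim that there are open normal subgroups $U_0\supset U_1\supset\cdots$ of $U$, \emph{independent of the gallery}, such that
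\[
M\cap B_j\text{ covers }U_{2j}\qquad\text{and}\qquad M\cap Y_{A_j}\text{ covers }U_{2j+1}.
\]
The group $U_0$ exists because $M\cap B_0$ is large.

Suppose $M\cap B_j$ covers $U_{2j}$. Take its commutators with the elements of $Y_{A_j}$ that normalize $M$. By \eqref{dense}, the closure of $M\cap Y_{A_j}$ contains $[B_j\cap U_{2j},A_j\cap U]$. This is the $\kappa_j$-conjugate of a fixed open subgroup of $A_0(\KK_P)$, by the generation principle. This gives $U_{2j+1}$.

Next, $Y_{A_j}\cap B_{j+1}$ covers $U$, by Lemma~\ref{meet} and \eqref{dense}. Lemma~\ref{insert} with $b'=b''=1$ then shows that the closure of $M\cap B_{j+1}$ contains the commutator subgroup of $B_{j+1}\cap U_{2j+1}$. This gives $U_{2j+2}$ and proves the claim.

Choose an open subgroup $U'\subset U$ such that conjugation by $U'$ moves $\eta'$ and $\eta''$ within $\eta'U_{2k}$ and $\eta''U_{2k}$. Let $g\in N$ be close to $1$. By Lemma~\ref{gallery}(2) there is a gallery as above with $C_k=gC_0$, all $\kappa_j\in U'$, $\kappa_0=1$ and $\kappa_k=g$. By Lemma~\ref{meet} and \eqref{dense}, we can choose
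\[
b'_j\in B_j\cap Y_{A_{j-1}}\cap Y_{A_j}\quad(0<j<k),\qquad b'_0\in B_0\cap Y_{A_0}\cap g^{-1}Y_{A_{k-1}}g,
\]
arbitrarily close to the adele that is $\kappa_j\eta'\kappa_j^{-1}$ at $P$ and $1$ elsewhere. Put $b'_k=gb'_0g^{-1}$. Choose $b''_j$ in the same way and put $b_j=[b'_j,b''_j]$.

By the claim, Lemma~\ref{insert} applies in $A_j$. So $b_{j+1}$ is obtained from the word $b_j$ by inserting elements of $M$. By the choice of $M$ and $U$, each initial segment of this word conjugates $M$ into $N$. Hence $Nb_{j+1}=Nb_j$, and so $gb_0g^{-1}b_0^{-1}\in N$. As $g\in N$, this gives $g\in b_0^{-1}Nb_0=N_{\eta^{-1}}$.
\end{proof}

\section{Symbols and the proof of Theorem~\ref{tech2}}

This section computes a non-standard metaplectic kernel in the sense of \cite{AM}, by reciprocity arguments in the style of \cite{BMS}. Avni and Meiri invoke the Generalized Riemann Hypothesis at this stage. We avoid it in Step 2 below, by using a torus in which the given residue class is an S-unit.

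\begin{proof}[Proof of Theorem~\ref{tech2}]
By assumption, the intersections of $N$ with the open subgroups of $W$ define a group topology on $\Lambda$. Let $\C E$ be the preimage of $W_m\times\GG$ in the completion. It is a central extension of $W_m\times\GG$ by the discrete group $\C A=\GA/N$, and it contains $\Lambda$. The closure of $N$ gives a continuous splitting $s$ over $W$. For $g\in\GA$ we have $s(g)^{-1}g=gN\in\C A$.

For a finite set $P$ of good places, the groups $G(\KK_P)$ and $W_P$ are perfect. So lifts of elements of $G(\KK_P)$ commute with lifts of elements that are trivial at $P$. Let $\C A_0\subset\C A$ be generated by the images of all $H_2(G(\KK_P),\mathbb Z)$. Then $\C E/\C A_0$ splits uniquely over each $G(\KK_P)$, compatibly with $s$. These splittings combine to a retraction onto $\C A/\C A_0$. Hence $\GA\to\C A/\C A_0$ extends to a homomorphism on $\Lambda$, and it suffices to show that $\C A_0$ is finite.

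For $x,y\in\KK_P^\times$, let $c_P(x,y)$ be the commutator of lifts of $\theta^\vee(x)$ and $\alpha^\vee(y)$. Over an infinite field, $H_2$ of a quasi-split simply connected group is generated by the Steinberg symbols of a long root \cite{Deo}. In our case these are the commutators just defined.

The same holds over the ring $\KK_P$. Indeed, each of its residue fields is a filtered colimit of direct factors. So a class in $H_2$ is a sum of symbols on each part of some partition of $P$ into a standard number of parts, and $H_2$ is additive for products of perfect groups. Thus the $c_P(x,y)$ generate $\C A_0$.

The symbols are bimultiplicative, continuous, and trivial on pairs of units. For a unit $u$ and a uniformizer $\pi$ at $v$, the element $\lambda_v(u)=c_v(u,\pi)$ is therefore independent of $\pi$. Since $c_v(1-\pi,\pi)=1$ for every $\pi$, it depends only on the residue class of $u$.

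Let $F/\KK$ be a quadratic field split at $P$ over which $G$ has a chamber (Lemma~\ref{gallery}(1)). Then $\theta^\vee$ and $\alpha^\vee$ define commuting $\KK$-homomorphisms $F^1\to G$. Let $\Sigma\supset S\cup m\cup P$ be a finite set outside which they map units into $W$. Suppose $a,b\in F^1$ have images in $W_v$ for all $v\in\Sigma\setminus(S\cup P)$. These images commute in $\Lambda\subset\C E$, so
\begin{equation}\label{rec}
c_P(a,b)\,c_{P'}(a,b)=1,
\end{equation}
where $P'$ consists of the places outside $\Sigma$ at which $a$ or $b$ is not a unit. Such places split in $F$.

By Dirichlet's theorem for ray classes, elements $z/\bar z$ can approximate any prescribed values at $\Sigma\setminus S$ while being units outside $\Sigma$, except at one \textit{extra place} where the valuation is $\pm1$.

\textit{Step 1: The $\lambda_v(u)$ generate $\C A_0$.} Choose $a$ close to $x$ at $P$ and close to $1$ on the rest of $\Sigma\setminus S$. Then choose $b$ close to $y$ at $P$, and close to $1$ on the rest of $\Sigma\setminus S$ and at the extra place of $a$. If $v$ is the extra place of $b$, then \eqref{rec} gives $c_P(x,y)=\lambda_v(a)^{\pm1}$.

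\textit{Step 2: $\C A_0$ has exponent dividing $w=2(2^d-1)(3^d-1)$, where $d=2[K:\mathbb Q]$.} Let $v$ be a good place with residue field of order $q$. We may assume $u\not\equiv\pm1$. Choose $a\in B_0\cap\GA$ which has an eigenvalue congruent to $u$ at $v$ and which generates a quadratic field $F$. We use the embedding $F^1\to B_0$ for both variables, so that \eqref{rec} holds with the symbols squared. It applies to all internal powers of $a$, since they lie in $\GA$.

Let $t$ be an integer congruent to $2$ modulo the odd part of $q-1$ and to $3$ modulo its $2$-part. Choose a totally positive $z\in F$ whose ideal is a prime above $v$ times one further prime, of degree one over a place $v'\notin\Sigma$. We require $z$ to be close to $t$ at the divisors of $q-1$, and close to $1$ at the other finite places of $\Sigma\setminus\{v\}$. Put $b=z/\bar z$.

Taking the absolute norm of $z$ shows that the order $q'$ of the residue field at $v'$ satisfies $q'\equiv t^d\bmod(q-1)$. Hence $\gcd(q-1,q'-1)$ divides $w/2$. So there is an internal integer $k$ with $k\equiv w/2\bmod(q-1)$ and $k\equiv0\bmod(q'-1)$. Reciprocity for $a^k$ and $b$ gives
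\[
\lambda_v(u)^w=\lambda_v(a^k)^2=\lambda_{v'}(a^k)^{\pm2}=1.
\]

\textit{Step 3: $|\C A_0|\leq w^2$.} Fix $P$, and take $F$ and $\Sigma$ as in \eqref{rec}. Choose $b$ of valuation $1$ at each place of $P$ and close to $1$ on the rest of $\Sigma\setminus S$. For a unit $u\in\KK_P$, choose $a=z/\bar z$ with $z$ close to $(u,1)$ at $P$. We take $z$ close to $1$ on the rest of $\Sigma\setminus S$ and at the extra place of $b$. Then $c_P(u,b)=\lambda_v(b)^{\pm1}$, where $v$ is the extra place of $a$.

The prime of $z$ above $v$ can be almost any prime of degree one in a ray class that depends homomorphically on $u$. Let $F_1$ be the ray class field and $F_2=F(\mu_w,b^{1/w})$. We get a homomorphism from the units of $\KK_P$ to ${\rm Gal}(F_1\cap F_2/F)$, a group of order at most $w^2$. For $u$ in its kernel, Chebotarev's theorem lets us choose the prime to split in $F_2$. Then $b$ is a $w$-th power at $v$, and $c_P(u,b)=1$ by Step 2. So the $\lambda_v$ with $v\in P$ generate a group of order at most $w^2$, for every $P$.
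\end{proof}

\section{Rational points and the proof of Theorem~\ref{tech3}}

Let $T$ be a large standard finite set of places that contains $m$ and the archimedean and dyadic places. A group is \textit{$T$-standard} if over $\KK_T$ it is identified with a standard group. For a subgroup of such a group, the identification is required to be conjugation by an element infinitely close to $1$. For a $T$-standard group $H$, let $I(H)$ be the group of points of $H(\KK)$ that are infinitely close to $1$ at $T$. Our aim is to show that the normal subgroup in Theorem~\ref{tech3} contains $I(G)$.

\begin{lemma}\label{inf}
Let $H$ be semisimple, simply connected and $T$-standard.
\begin{enumerate}
\item Let $H$ be of type $D_4$ or $E_6$ and let $B$ be a $T$-standard long subgroup. Every $\KK$-embedding $B\to H$ infinitely close to the inclusion is conjugation by an element of $I(H)$. In particular, the normal closure of $I(B)$ in $I(H)$ is normalized by $I(H^\ad)$.
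\item Let $X\unlhd I(H)$ contain $I(R)$, where $R$ is connected, $T$-standard, has weak approximation and lies geometrically in no proper normal subgroup of $H$. Let $P$ be a finite set disjoint from $T$ at which all factors of $H$ are isotropic. Then $X$ approximates each infinitesimal element of $H(\KK_T)$ simultaneously with each element of $H(\KK_P)$. So $X=I(H)$ if $X$ is open for the places $T\cup P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The conjugating elements form a torsor under the simply connected group $Z(B)$, with an infinitesimal point over $\KK_T$.

(2) By the generation principle and overspill, an infinitesimal element of $H(\KK_T)$ is a bounded product of infinitesimal conjugates of infinitesimal elements of $R(\KK_T)$. At $P$ use Lemma~\ref{local}(1). Now approximate all factors.
\end{proof}

\subsection{Quaternion algebras}

We use Kai's theorem \cite{Kai} in the following form, which over $\mathbb Q$ goes back to \cite{HSW}. Let $e_1,\dots,e_r$ be distinct elements of a number field $F$, and let $\Sigma$ be a sufficiently large finite set of places. For $v\in\Sigma$ let $(x_v,y_v)\in F_v^2$ satisfy $x_v\neq e_iy_v$ for all $i$. Then there are $\Sigma$-integers $x,y$ such that all $x-e_iy$ generate prime ideals and $(x,y)$ approximates the $(x_v,y_v)$. At the archimedean places the approximation holds up to a positive scalar.

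\begin{lemma}\label{conics}
Let $a_1,a_2\in F^\times$ be independent modulo squares and let $e_1,\dots,e_4\in F$ be distinct. Let $Q$ be a quaternion algebra over $F$, split outside a finite set $\Sigma$ that contains the archimedean places. Then solutions $t_v$, $v\in\Sigma$, of
\[
(a_1,(t-e_1)(t-e_2))\cong Q\cong(a_2,(t-e_3)(t-e_4))
\]
can be approximated by a solution $t\in F$.
\end{lemma}

\begin{proof}
We may enlarge $\Sigma$, since outside $\Sigma$ each $t_v$ of large absolute value is a solution. Put $(x_v,y_v)=(t_v,1)$. Let $s_i$ be the sum over $\Sigma$ of the invariants of $(a,x_v-e_iy_v)$, where $a=a_1$ for $i\leq2$ and $a=a_2$ otherwise. Reciprocity for $Q$ gives $s_1=s_2$ and $s_3=s_4$.

Take a place that is inert in $F(\sqrt{a_1})$ and split in $F(\sqrt{a_2})$. Multiplying $(x_v,y_v)$ by a uniformizer there changes $s_1$ and $s_2$ only. The same works for $s_3$ and $s_4$, so we may assume that all $s_i$ vanish. Take $x,y$ from Kai's theorem. Outside $\Sigma$, the algebra $(a,x-e_iy)$ can ramify at only one prime, and by reciprocity it does not. Hence $t=x/y$ works.
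\end{proof}

\begin{proposition}\label{quat}
Let $F$, $Q$ and $\Sigma$ be internal and as in Lemma~\ref{conics}. Let $X\subset\SL_1(Q)$ be a non-central subgroup normalized by all elements of $Q^\times$ close to $1$ at $\Sigma$. Then $X$ is open for the places $\Sigma$.
\end{proposition}

\begin{proof}
The closure of $X$ at $\Sigma$ is open by the generation principle. Choose a small open subgroup $U_1$ in it, and let $U$ be the product of $U_1$ with a small open group of scalars. Such external subgroups exist at the archimedean places too. Put $Y=\SL_1(Q)\cap U_1$ and $Y'=Q^\times\cap U$, and replace $X$ by $X\cap Y$. Then $X$ is normal in $Y'$ and dense in $Y$. By Lemma~\ref{local}(1), it stays dense when finitely many places are added to $\Sigma$. We show $X=Y$.

\textit{Step 1: $Y/X$ has exponent $2$.} We recall a standard fact. Two elements of norm $1$ and trace $\tau$ whose product has trace $t$ generate the algebra
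\[
(\tau^2-4,\delta)\cong(t^2-4,\delta),\qquad\delta=(t-2)(t+2-\tau^2),
\]
provided the entries are non-zero. This algebra always contains such a pair, and the pair is unique up to conjugation.

Fix two places outside $\Sigma$. Choose $x\in X$, of trace $\tau$, such that $F(x)$ is inert at the first place and split at the second. Take generic $g_0,g_1\in Y$, with $g_1$ so close to $1$ that
\[
y_0=[x,g_0],\qquad[y_0,g_1]=\eta_0^2\quad\text{with }\eta_0\in U_1.
\]
Each coset of $X$ in $Y$ contains a generic element $\eta$ close to $\eta_0$ such that $F(\eta)$ is split at the first place and inert at the second. Let $r$ be its trace.

The product map of two conjugacy classes is submersive at a generating pair. So at $\Sigma$ we can write $\eta^2=y_1y_2$, where $y_1,y_2$ have the same trace $t$ and each is a product of two $U$-conjugates of $x^{\pm1}$. By the fact above, this $t$ solves
\[
(\tau^2-4,(t-2)(t+2-\tau^2))\cong Q\cong(r^2-4,(t-r)(t+r)).
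\]
Lemma~\ref{conics} gives a nearby solution $t\in F$. Hence $\eta^2=y_1y_2$ over $F$, where each $y_i$ has trace $t$ and is a product of two elements of trace $\tau$. Conjugating the factors by $F(\eta)^\times$, and then by $F(y_i)^\times$, we can make them close to the local ones. By weak approximation in $F(x)^\times$, they are then $Y'$-conjugates of $x^{\pm1}$. So $\eta^2\in X$.

\textit{Step 2: $Y'/X$ is abelian.} This adapts the multinorm argument of Platonov and Rapinchuk \cite[Chapter~9]{PR}. Let $y,g\in Y'$. Choose $y_1,y_2\in yX$ regular semisimple, such that $F(y_2)$ splits at the places outside $\Sigma$ where $\Nrd g$ is not a norm from $F(y_1)$. By the Hasse--Minkowski theorem there are $c_i\in F(y_i)\cap Y'$ with $\Nrd(c_1c_2)=\Nrd g$. At $\Sigma$ we use scalar solutions here.

Thus $g\in Yc_1c_2$, and both $c_i$ commute with $y$ modulo $X$. Since $Y/X$ is abelian, taking $y\in Y$ shows that $Y/X$ is central in $Y'/X$. Taking $y$ arbitrary then proves the claim.

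\textit{Step 3.} The commutators $[a,b]$ of generating pairs in $U$ fill an open set. If $g\in Y$ lies in this set, approximate $b$ by a rational solution of the linear equation $\Trd(gb)=\Trd(b)$. Then approximate $a$ by a rational solution of the linear equation $ab=gba$. So $g\in[Y',Y']\subset X$. As $X$ is dense, $X=Y$.
\end{proof}

\begin{corollary}\label{quatcor}
Let $R={\rm Res}_{E/\KK}\SL_1(Q)$ be $T$-standard, with $E$ \'etale. Let $X\unlhd I(R)$ be normalized by $I(Q^\times)$. Then $X=I(R)$ in each of the following cases.
\begin{enumerate}
\item $Q$ is split outside $T$, and $X\supset I(F^1)$ for a $T$-standard torus $F^1\subset R$ with $F/\KK$ quadratic, projecting non-trivially to all factors.
\item $X\supset I((EF)^1)$ for a $T$-standard maximal torus $(EF)^1$, where the quadratic field $F/\KK$ is unramified at those places outside $T$ over which $Q$ ramifies.
\end{enumerate}
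\end{corollary}

\begin{proof}
Apply Proposition~\ref{quat} to each factor and use Lemma~\ref{inf}(2). In case (2) we also need density at the ramified places outside $T$. There the algebra is $F'\oplus F'j$, with $F'$ unramified and $j^2=\pi$ a uniformizer. Choose $t\in F'^1$ with $t-\bar t$ a unit. The $j$-coefficient of $(1+cj)t(1+cj)^{-1}$ is $(\bar t-t)c/(1-\pi c\bar c)$, which takes all integral values. The other coefficient depends only on $c\bar c$. So each element of norm $1$ is an element of $F'^1$ times a conjugate of $t$.
\end{proof}

\subsection{Groups of type $D_4$}

\begin{lemma}\label{su3}
Let $A=\SU_3$ over a quadratic field and $B_a\subset A$ be $T$-standard. Then $I(B_a)$ normally generates $I(A)$.
\end{lemma}

\begin{proof}
Choose generic $c_0\in I(A)a$ and $b_0\in I(B_{c_0})$. Then $c_0\perp a-b_0a$. For $g\in A(\KK)$ close to $b_0$, the Hasse--Minkowski theorem gives $c\perp a-ga$ close to $c_0$ with $h(c,c)=h(a,a)$. By Witt's theorem, $c\in I(A)a$ and $ba=ga$ for some $b\in B_c(\KK)$ close to $b_0$. So $g\in I(B_c)I(B_a)$. The normal closure is thus open, and Lemma~\ref{inf}(2) applies.
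\end{proof}

\begin{proposition}\label{d4}
Let $H$ be simply connected of type $D_4$ and $B\subset H$ a long subgroup, both $T$-standard. Then $I(B)$ normally generates $I(H)$.
\end{proposition}

\begin{proof}
It suffices to treat standard $H$ and $B$, with $T$ enlarged as we please. Indeed, every step of the proof, including the results above, uses a number of conjugates bounded by an absolute constant. So in general, transfer shows that the normal closure is open for some finite set of places $T\cup P$. Groups of type $D_4$ are isotropic at all finite places, so Lemma~\ref{inf}(2) then finishes the proof.

Choose a standard quadratic field $F_0$ that splits the quaternion algebras of $B$ and $Z(B)$, and a standard chamber $C$ over $F_0$ with $B(C)=B$. Outside $T$, we may assume that $F_0$ is unramified and that $H$, $B$ and $Z(B)$ are quasi-split. Let $X$ be the normal closure of $I(B)$. It is normalized by $I(H^\ad)$.

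We only consider chambers over internal quadratic fields $F$ that are identified with $F_0$ at $T$, and only those infinitely close to $C$ at $T$. Write $\TT(C')$ for the torus $C'\cap\bar C'$, and $\TT^\ad(C')$ for its image in $H^\ad$.

For $B'=B(C')$, write $B'=\SL_1(Q)$ and $Z(B')={\rm Res}_{E/\KK}\SL_1(Q')$, where $E$ is the cubic \'etale algebra of $H$. The normalizer of $B'$ in $H^\ad$ is
\[
\NN(B')=\{(b,x)\in Q^\times\times Q'^\times\mid\Nrd b=\Nm_{E/\KK}\Nrd x\}/E^\times.
\]
Each $x\in I(Q'^\times)$ occurs in an element of $I(\NN(B'))$. Modulo $I(B')I(Z(B'))$, such an element is determined by $\nu=\Nrd x\in I(E^\times)$. For elements of $I(H)$ we can take $\nu\in\KK$. Call $C'$ \textit{full} if $X$ contains $I(B')$ and $I(Z(B'))$. In that case $X\supset I(A(C'))$ by Lemma~\ref{su3}. Also $X\supset I(\TT(C'))$, because $\TT(C')$ is the direct product of $\alpha^\vee(F^1)\subset A(C')$ and $(EF)^1\subset Z(B')$.

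\textit{Step 1: $C$ is full.} By Lemma~\ref{su3}, $X$ contains $I(A(C))$. If $B=B_e$, it thus contains $I(\TT_e)\subset I(Z(B))$. Apply Corollary~\ref{quatcor}(1).

\textit{Step 2: Passing to adjacent chambers.} The tori of all chambers over $F$ are canonically isomorphic over $\KK$, compatibly with conjugation and with the center of $H$. Let $C'$ be full and $C''$ adjacent to it. Corresponding elements of $I(\TT^\ad(C'))$ and $I(\TT^\ad(C''))$ have isomorphic torsors of lifts to $H$, with matching infinitesimal points at $T$. So their quotient comes from $I(H)$. It lies in the derived group of the Levi subgroup shared by $C'$ and $C''$, which is $Z(B(C'))$ or a subgroup of $A(C')$. Hence corresponding elements are congruent modulo $X$, and $X\supset I(\TT(C''))$.

By Corollary~\ref{quatcor}(2), $C''$ is therefore full, provided $Z(B(C''))$ is quasi-split at the places outside $T$ that ramify in $F$.

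\textit{Step 3: Modulo $I(B')I(Z(B'))$, each element of $I(\NN(B'))$ is a product $t_1t_2$ with $t_i\in I(\TT^\ad(C_i))$, where $B(C_i)=B'$ and the field $F_i$ of $C_i$ splits $B$. For elements of $I(H)$ one can take $t_i\in I(\TT(C_i))$.}

Choose $F_1,F_2$ that agree with $F_0$ at $T$ and split $B$ and $B'$. They also split $Z(B')$, since $H$ is quasi-split outside $T$. So the chambers $C_i$ exist. We impose a further condition at the places $v\notin T$ over which $\nu$ is not a norm from $EF_1$. There we take $F_{2,v}$ to be a field different from $F_{1,v}$. If $E_v$ has a quadratic factor different from $F_{1,v}$, we take that factor.

Then $EF_1$ and $EF_2$ are not the same field at any place above such a $v$. So $\nu$ is everywhere locally a product of norms from $EF_1$ and $EF_2$. By the Hasse--Minkowski theorem, $\nu=\Nm(c_1)\Nm(c_2)$ with $c_i\in I((EF_i)^\times)$. Put $t_i=(\Nm_{EF_i/F_i}c_i,c_i)$. If $\nu\in\KK$, argue with $\KK$ in place of $E$.

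\textit{Step 4: $I(\NN(B))$ centralizes $I(H)/X$.} By Step 3, it suffices to consider $t\in I(\TT^\ad(C_1))$ with $B(C_1)=B$. By Lemma~\ref{inf}(2), each coset of $X$ contains an element $g$ arbitrarily close to $1$ at $T$ and at the ramified places of $F_1$. Join $C_1$ to $gC_1$ by a gallery that stays close to $C_1$ at these places. By Step 2, all its chambers are full and $t\equiv gtg^{-1}$ modulo $X$. In particular, $X^+:=X\cdot I(\NN(B))$ is normalized by $I(H)$.

\textit{Step 5: If $C'$ is full, then $I(\NN(B(C')))\subset X^+$.} Consider $t\in I(\TT^\ad(C_1))$ as in Step 3. The chambers adjacent to $C_1$ with the same $A$ have as their groups $B$ the $B_e$, with $e$ in a fixed hermitian plane. The quaternion algebra of $B_e$ is $(F_1,\delta h(e,e))$ for a constant $\delta$. Since $F_1$ splits $B$, the Hasse--Minkowski theorem gives such a chamber $C_2$ with $B(C_2)\cong B$. By Step 2, $t$ is congruent to an element of $I(\NN(B(C_2)))$. By Lemma~\ref{inf}(1), this group is $I(H)$-conjugate to $I(\NN(B))$.

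\textit{Step 6.} Let $g\in I(H)$ and join $C$ to $gC$ by a gallery over $F_0$. All its chambers are full by Step 2. If two successive chambers have different groups $A$, then they share the group $B'$. By the Skolem--Noether theorem in $Q'$, an element of $I(\NN(B'))$ then carries one $A$ to the other.

By Step 5, after multiplying $g$ by an element of $X^+$ we may thus assume that it normalizes $A(C)$. By Witt's theorem, after a further multiplication by an element of $I(A(C))$ it normalizes $B$. Hence $I(H)\subset X^+$. Finally, $I(H)\cap I(\NN(B))\subset X$ by the last sentence of Step 3.
\end{proof}

\subsection{The proof of Theorem~\ref{tech3}}

Let $X$ be the given normal subgroup. In type $D_4$ put $B=B_0$. In type $E_6$, let $K'$ be the quadratic \'etale algebra defined by the Galois action on the diagram. As no real form of $G$ is $E_{6(-26)}$, the group $G$ is split at the real places of $K'$. So, as in Lemma~\ref{gallery}(1), there is a standard chamber $C$ over $K'$. We put $B=B(C)$.

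By the normal subgroup theorem, $X$ contains a standard $S'$-arithmetic subgroup for each standard finite $S'\supset S$ disjoint from $m$. So $X$ has non-central standard elements in every standard simple subgroup of $G$. We replace $X$ by the normal closure of $X\cap B(K)$, to which the same remark applies. Then $X$ is a countable union of internal sets. By Lemma~\ref{inf}(1), it is normalized by $I(G^\ad)$, and $X\cap B$ satisfies the hypothesis of Proposition~\ref{quat}. So $X\cap B$ is open for the places $T$. Its closure contains a standard neighborhood of $1$, and hence $X\supset I(B)$.

\begin{proposition}\label{e6}
$X$ contains $I(G)$.
\end{proposition}

\begin{proof}
In type $D_4$ this is Proposition~\ref{d4}, so let $G$ be of type $E_6$. The chamber $C$ identifies $Z(B)$ with $\SU(V)$. Here $V=vD\perp v'D$ is a hermitian plane over an algebra $D$ of degree $3$ with center $K'$ and a unitary involution $*$. We normalize its form $h$ by $h(v,v)=1$ and put $h'=h(v',v')$. Let $V_\lambda$ be obtained by replacing $h'$ with $\lambda h'$.

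Write $B=B_{e_0}\subset A(C)$. The stabilizer of the line of $e_0$ in $A(C)$ acts on $\SU(V)$ by rescaling $v'$ through its character on that line. So if $e$ has $\lambda$ times the length of $e_0$, then $Z(B_e)$ is the twist $\SU(V_\lambda)$, with the same subgroup $\SU(vD)$. Every $\lambda\in I(\KK^\times)$ occurs for some $e$ infinitely close to $e_0$. Moreover $X\supset I(B_e)$. This is Lemma~\ref{su3} if $K'$ is a field, and otherwise the $B_e$ are conjugate to $B$.

For a non-degenerate $D$-line $w$, let $\sigma_w$ be $-1$ on $w$ and $1$ on $w^\perp$. A \textit{quasi-reflection} in $w$ is a unitary map that is trivial on $w^\perp$. Fix $w_0=(v+v'y_0)D$, where $y_0$ is a non-zero infinitesimal multiple of a generic standard element of $D$. Then $\sigma_v\sigma_{w_0}+\sigma_{w_0}\sigma_v$ generates a standard cubic \'etale algebra $F_0$ of self-adjoint maps.

Let $F$ be such an algebra on $V_\lambda$, infinitely close to $F_0$. Its centralizer in $\SU(V_\lambda)$ is an almost direct product of $R_F={\rm Res}_{F/\KK}\SU_2$ and a torus $\TT_F$ of dimension $2$. The derived group $H_F$ of the centralizer of $\TT_F$ in $G$ has type $D_4$ and contains $B_eR_F$. So Proposition~\ref{d4} gives
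\begin{equation}\label{RF}
I(R_F)\subset X.
\end{equation}

\textit{Step 1: $I(\SU(vD))\subset X$.} For a line $w=(v+v'y)D\subset V_\lambda$, define a symmetric element $q\in D$ by
\begin{equation}\label{q}
\lambda y^*h'y=(1-q)(1+q)^{-1}.
\end{equation}
Let $q_0$ belong to $w_0$. For $x\in\SU(vD)\subset D$, a Schur complement shows that $g=x\sigma_v\sigma_w$ has reduced characteristic polynomial $\Nrd(t^2-t(1+x)q+x)$. As $g$ is special unitary, this polynomial is reciprocal with coefficients in $\KK$ once
\begin{equation}\label{two}
\Trd((1+x)q)\in\KK\qquad\text{and}\qquad\Trd x+s_2((1+x)q)\in\KK.
\end{equation}
Here $s_2$ is the second elementary symmetric function of the eigenvalues. These are one linear and one quadratic equation in the nine coordinates of $q$.

For $x=\exp(\varepsilon\xi)$, the equations divided by $\varepsilon$ become $\Trd(\xi q)=\Trd(\xi q^2)=0$ at $\varepsilon=0$. Take a generic skew $\xi$ orthogonal to $\KK[q_0]$. Then $\xi$ and $\xi q_0+q_0\xi$ are linearly independent, so $q_0$ is a smooth solution. Also the form $\Trd(\xi q^2)$ is non-degenerate.

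Hence there is a non-empty open set of $x$, arbitrarily close to $1$ at $T$, for which \eqref{two} defines a quadric of rank at least $7$ with a smooth $\KK_T$-point close to $q_0$. For rational $x$ in this set, there is thus a rational solution $q$ close to $q_0$.

To realize $q$, choose $n\in K'\otimes\KK$ close to $\Nrd y_0$ and put
\[
\lambda=\Nrd((1-q)(1+q)^{-1})/(n\bar n\Nrd h').
\]
The solutions $y$ of \eqref{q} with $\Nrd y=n/\lambda$ form a torsor under a simply connected group. So there is a rational one close to $y_0$. Now $F=\KK[g+g^{-1}]$ is infinitely close to $F_0$, and $g\in I(R_F)\subset X$. In the same way $\sigma_v\sigma_w\in X$, so $x\in X$. Thus $X\cap\SU(vD)$ is open. It has non-central standard elements, so it contains $I(\SU(vD))$.

Since $D$ has odd degree, a hermitian line is determined up to a scalar by its real signatures. So each line $w\subset V$ infinitely close to $vD$ is the image of $vD$ under an infinitesimal similitude. The group $I({\rm PGU}(V))$ lifts to $I(G^\ad)$, because the normalizer of $B$ maps onto ${\rm PGU}(V)$ with kernel $B$. Therefore $X$ contains $I(\SU(w))$ for all these lines, and $I({\rm U}(V))$ normalizes $X\cap\SU(V)$.

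\textit{Step 2: For $w$ close to $w_0$, infinitesimal quasi-reflections in $vD$ and in $w$ with the same reduced norm $z$ are congruent modulo $X$.} By Step 1, it suffices to find one such congruent pair. Let $F$ be generated by $\sigma_v\sigma_w+\sigma_w\sigma_v$. An element $x\in I((FK')^1)$ defines quasi-reflections $x_v$ and $x_w$ of reduced norm $\Nm_{FK'/K'}x$. They are congruent by \eqref{RF}. If $F$ is not a field, this covers every $z$.

Otherwise let $F'$ be the algebra attached in the same way to $nw$, where $n\in X\cap\SU(V)$ is close to $1$ at $T$. Quasi-reflections in $nw$ are congruent to their conjugates in $w$. So it suffices to write
\[
z=\Nm(x)\Nm(x'),\qquad x\in I((FK')^1),\quad x'\in I((F'K')^1).
\]
By Lemma~\ref{inf}(2) we can prescribe $F'$ at finitely many places outside $T$. We make it split wherever $z$ is not a local norm from $(FK')^1$. Using two more places, we give it Galois group $S_3$ over $FK'$.

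Choose $x=u/\bar u$ infinitesimal at $T$, such that $z/\Nm(x)$ is a local norm from $(F'K')^1$ at the places outside $T$ where $z$ is not a unit or $FF'K'$ ramifies. We can take $u$ to have only one further prime divisor, of degree one. Both cosets of $A_3$ in $S_3$ contain a permutation with a fixed point. So by Chebotarev's theorem we can arrange that $F'$ has a factor of degree one at this prime. If $K'$ is split, we choose $x\in F^\times$ directly in the same way.

Now $z/\Nm(x)$ is a local norm everywhere, and at $T$ it is the cube of an infinitesimal element. The possible $x'$ form a torsor under a torus of dimension $2$, so $x'$ exists.

\textit{Step 3: $I(\SU(V))\subset X$.} Let $g_0\in I(\SU(V))$ be a generic product of infinitesimal quasi-reflections in $vD$ and $w_0$. For $g$ close to $g_0$, put $u=(g-1)^{-1}v$, and let $r$ be the quasi-reflection in $vD$ with $ru=gu$. Then $r^{-1}g$ is a quasi-reflection in $u^\perp$, which is close to $w_0$. So $g\in X$ by Step 2. Apply Lemma~\ref{inf}(2).

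\textit{Step 4.} Let $g_0\in I(H_{F_0})$ be generic and let $N_B$ be the normalizer of $B$ in $G$. The central involution of $B$ inverts a maximal torus of $H_{F_0}$. Its product with its $g_0$-conjugate is therefore a generic element of such a torus, and is regular in $G$. So $N_B\cap g_0N_Bg_0^{-1}$ has identity component $\TT_{F_0}$. The $N_B$-orbit of $g_0N_B$ thus has dimension $36$, and the torus supplies four more parameters. Since $\dim G/N_B=40$, the map $N_B\times H_{F_0}\to G/N_B$ is submersive at $(1,g_0)$.

Let $g\in G(\KK)$ be close to $g_0$. Then the identity component of $N_B\cap gN_Bg^{-1}$ is a $\KK$-torus, conjugate to $\TT_{F_0}$ over $\KK_T$ by an element close to $1$. The derived group $H$ of its centralizer is $T$-standard of type $D_4$, and it contains $B$ and $gBg^{-1}$. Lemma~\ref{inf}(1) for $H$ gives $g\in I(H)I(Z(B))$. This lies in $X$ by Proposition~\ref{d4} and Step 3. So $X$ is open, and Lemma~\ref{inf}(2) applies.
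\end{proof}

The group $I(G)$ is a countable intersection of internal sets, and $X$ is a countable union of internal sets. By saturation, $X$ contains $G(\KK)\cap\prod_{v\in T}U_v$ for standard neighborhoods $U_v$ of $1$. For $v\in T\setminus m$, the conjugates of $U_v$ generate $G(K_v)$ in boundedly many steps. This is Lemma~\ref{local}(1) at the finite places and follows from \cite{KLM} at the archimedean ones. By weak approximation and normality in $\Lambda$, the conditions at these places can be dropped. This proves Theorem~\ref{tech3}.\qed

\section{Lattices and the proof of Theorem~\ref{lie}}

By the arithmeticity theorem \cite{Mar}, the image of $\Gamma$ in the adjoint group is an arithmetic subgroup of $G^\ad(K)$. Here $G$ has type $D_4$ or $E_6$, is quasi-split at one archimedean place and is compact at the others. So Theorem~\ref{main} applies to a normal subgroup of finite index in this image.

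Let $\gamma\in\Gamma$ be non-central. Some commutator $[\gamma,g]$ has non-trivial image in that subgroup. Hence finitely many translates of one ball of $\|\cdot\|_\gamma$ cover $\Gamma$. This gives both finite conjugacy width and boundedness. Since $\Gamma$ contains a free group, a non-trivial word takes a non-central value. So it has finite width as well. This proves (1).

Now let $\Gamma$ be cocompact, so that $G$ is anisotropic. At every finite place, $G$ has a maximal parabolic subgroup of the type defined by $\alpha$ \cite{Tits}. By the Hasse principle, $G$ must therefore be compact at some real place $v$. Every finite index subgroup of $\Gamma$ has dense image in the compact connected group $G^\ad(K_v)$. Give this group a bi-invariant metric of diameter $1$.

Let $s_1,\dots,s_r$ generate $\Gamma$ and let $\varepsilon>0$. Choose a non-central $\gamma$ whose image is within $\varepsilon$ of $1$. As $\dl\gamma\dr$ has finite index, there are $s'_i\in s_i\dl\gamma\dr$ with images within $\varepsilon$ of $1$. The set $\{\gamma,s'_1,\dots,s'_r\}$ normally generates $\Gamma$, and its word norm has diameter at least $1/\varepsilon$. So $\Delta_k(\Gamma)=+\infty$ for $k>r$.\qed

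\section{Closing remarks}

The bound in Theorem~\ref{main} is ineffective and depends on $\gamma$. We have not proven the uniform estimate conjectured in \cite{AM}, which would bound it in terms of the compact real places alone.

Among the real forms of $D_4$ and $E_6$ of rank at least $2$, the groups ${\rm SO}(6,2)$, $E_{6(-14)}$ and $E_{6(-26)}$ are not covered. They contain no split long root $\SL_3$, so the units used in Lemma~\ref{meet} are missing. Unit groups of division algebras of prime degree have no proper semisimple subgroups at all, and will need a different method.

\end{document}
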